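# Packing ⌊τ/2⌋ dijoins in every digraph

Claude

*Autonomous unpublished manuscript*

**Abstract.** Woodall conjectured that a digraph in which every dicut has at least $\tau$ arcs contains $\tau$ disjoint dijoins. Cornuéjols, Liu and Ravi used nowhere-zero flows to find $\lfloor\tau/6\rfloor$ disjoint dijoins. We prove that there are always $\lfloor\tau/2\rfloor$, and that they can be found in polynomial time. No connectivity assumption is needed. The only non-elementary ingredient is Edmonds' theorem on disjoint arborescences.

## 1. Introduction

Let $D=(V,A)$ be a finite digraph. Parallel arcs are allowed. Loops play no role, so we assume there are none. For $U\subseteq V$, let $\delta^+(U)$ and $\delta^-(U)$ be the sets of arcs leaving and entering $U$, and put $\delta(U)=\delta^+(U)\cup\delta^-(U)$.

A *dicut* is a set $\delta^+(U)$ with $\emptyset\ne U\ne V$ and $\delta^-(U)=\emptyset$. A *dijoin* is a set of arcs that meets every dicut. A *$k$-dijoin* meets every dicut in at least $k$ arcs.

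Woodall [13] conjectured that if every dicut has at least $\tau$ arcs, then there are $\tau$ pairwise disjoint dijoins. This is known for $\tau=2$ (Frank; see [11, Theorem 56.3]) and for source-sink connected digraphs [5, 10]. Schrijver [9] disproved the weighted version, in which arcs of weight zero are allowed.

### Previous bounds

To my knowledge, the best previous approximation factor for general digraphs is due to Cornuéjols, Liu and Ravi [3]. They proved that $D$ has $\lfloor\tau/k\rfloor$ disjoint dijoins if its underlying graph has a nowhere-zero circular $k$-flow, where $k\ge2$. They deduced the existence of

- $\lfloor\tau/6\rfloor$ disjoint dijoins in every digraph, computable in polynomial time;
- $\lfloor\tau p/(2p+1)\rfloor$ disjoint dijoins when the underlying graph is $6p$-edge-connected, without an algorithm.

A recent circular-flow theorem of Jafari [6] lowers $6p$ to $4p+2$ in the second statement. Tutte's 5-flow conjecture would improve the first bound to $\lfloor\tau/5\rfloor$. The value $k=2$ is available only when the underlying graph is Eulerian.

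Earlier, Shepherd and Vetta [12] obtained a *half-integral* packing of dijoins of value $\tau/2$. Reaching $\lfloor\tau/2\rfloor$ with an integral packing is singled out as a challenge in [3]. It is observed there that this bound would follow from Király's conjecture [7] that $D$ has two disjoint $\lfloor\tau/2\rfloor$-dijoins. Partitions into a $k$-dijoin and a $(\tau-k)$-dijoin are known for $k=1$ [2], and for all $k$ when the underlying graph is $\tau$-edge-connected [1].

### New results

**Theorem 1.** *Let $\tau$ be a positive integer. If every dicut of a digraph $D$ has at least $\tau$ arcs, then $D$ has $\lfloor\tau/2\rfloor$ pairwise disjoint dijoins. They can be found in polynomial time.*

This improves the factor $6$ to $2$. It also implies the bound $\lfloor\tau/k\rfloor$ of [3] for every $k\ge2$, with no flow or connectivity hypothesis. For example, three disjoint dijoins exist whenever $\tau\ge6$.

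We deduce Theorem 1 from a rooted version of Király's conjecture. Fix a vertex $r$, the *root*. A nonempty set $U\subseteq V\setminus\{r\}$ is a

- *source set* if $\delta^-(U)=\emptyset$;
- *sink set* if $\delta^+(U)=\emptyset$.

The dicuts are exactly the sets $\delta(U)$ for which $U$ is a source set or a sink set. Reversing every arc preserves the dicuts, as sets of arcs, and interchanges source sets and sink sets.

**Theorem 2.** *Suppose that every dicut of $D$ has at least $\tau\ge1$ arcs. For every root $r$, there is a partition $A=R\,\dot\cup\,B$ such that*

$$|R\cap\delta(U)|\ge\lfloor\tau/2\rfloor\quad\text{for every source set }U,$$

$$|B\cap\delta(U)|\ge\lfloor\tau/2\rfloor\quad\text{for every sink set }U.$$

The bound in Theorem 2 is best possible for every $\tau\ge2$ (Proposition 7).

### Method

If all degrees are even, an Eulerian orientation splits every dicut exactly in half. The difficulty is therefore parity. We correct the parity using a forest in which each arc is given up for only one of the two families of dicuts.

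The forest is grown greedily, in the spirit of Lovász's proof [8] of Edmonds' theorem. The main new step, based on Lemma 3, is that whenever the growth gets stuck, the set of unvisited vertices has equally many entering and leaving arcs. Its cut is then even, so no parity correction across it is needed.

The passage from Theorem 2 to Theorem 1 pairs out-arborescences with in-arborescences. This idea is due to Shepherd and Vetta [12] and is also used in [3].

Throughout Sections 2–5, we fix $D$, $r$ and $\tau$ as in Theorem 2.

## 2. A forest with balanced components

Call $X\subseteq A$ *source-removable* if

$$|\delta(U)\setminus X|\ge\tau-1\qquad\text{for every source set }U.$$

Define *sink-removable* in the same way, using sink sets. The empty set has both properties, and each property passes to subsets.

**Lemma 3.** *Let $X$ be source-removable and let $W\subseteq V\setminus\{r\}$. Suppose that*

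1. *no arc of $X$ has an end in $W$, and*
2. *for every $e\in\delta(W)$, the set $X\cup\{e\}$ is not source-removable.*

*Then $|\delta^+(W)|\le|\delta^-(W)|$.*

**Proof.** For $S\subseteq V$, put

$$b(S)=|\delta^+(S)\setminus X|-|\delta^-(S)\setminus X|.$$

This function is additive, that is, $b(S)=\sum_{v\in S}b(\{v\})$. Every source set $U$ satisfies $b(U)=|\delta(U)\setminus X|\ge\tau-1$. Call a source set *tight* if equality holds. By hypothesis 2, every arc of $\delta(W)$ leaves some tight set.

*Step 1: uncrossing.* We show that there is a laminar family $\mathcal L$ of tight sets such that every arc of $\delta(W)$ leaves some member of $\mathcal L$. Here laminar means that any two members are disjoint or nested.

Let $U,U'$ be tight sets with $U\cap U'\ne\emptyset$. Both $U\cap U'$ and $U\cup U'$ are nonempty, avoid $r$, and have no entering arcs. They are therefore source sets. Since

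$$b(U\cap U')+b(U\cup U')=b(U)+b(U')=2(\tau-1),$$

both are tight.

Moreover, every arc leaving $U$ or $U'$ leaves $U\cap U'$ or $U\cup U'$. By symmetry, consider an arc $xy$ leaving $U$. If $y\notin U'$, the arc leaves $U\cup U'$. If $y\in U'$, then $x\in U'$ because no arc enters $U'$, so the arc leaves $U\cap U'$.

Now consider lists of $|\delta(W)|$ tight sets, with repetitions allowed, such that every arc of $\delta(W)$ leaves some set in the list. Choose such a list maximizing the sum of the squared cardinalities of its sets. If two of its sets intersected without being nested, replacing them by their intersection and union would give another such list with a larger sum. So the distinct sets in the list form the required family $\mathcal L$.

*Step 2: partitioning $W$.* For $U\in\mathcal L\cup\{V\}$, define

$$U^\circ=U\setminus\bigcup\{U'\in\mathcal L:U'\subsetneq U\},\qquad C_U=W\cap U^\circ.$$

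By laminarity, the sets $U^\circ$ partition $V$, and two vertices of the same set $U^\circ$ belong to exactly the same members of $\mathcal L$. The sets $C_U$ partition $W$. Some parts may be empty.

We claim that

$$\text{no arc goes from }C_U\text{ to }U\setminus C_U.\tag{1}$$

Suppose that $xy$ is such an arc. If $y$ belonged to a member $U'\subsetneq U$ of $\mathcal L$, then $xy$ would enter the source set $U'$. Hence $y\in U^\circ$. As $y\notin C_U$, we have $y\notin W$, and so $xy\in\delta(W)$. But both ends of $xy$ lie in $U^\circ$, so it leaves no member of $\mathcal L$. This contradicts Step 1 and proves (1).

*Step 3: every part satisfies $b(C_U)\le0$.* For $U=V$, statement (1) says that no arc leaves $C_V$. Thus $b(C_V)\le0$.

Now let $U\in\mathcal L$. We have $|\delta(U)|\ge\tau$ and $|\delta(U)\setminus X|=\tau-1$, so some arc of $X$ leaves $U$. By hypothesis 1, its tail lies in $U\setminus W$. Therefore $U\setminus C_U$ is nonempty.

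No arc enters $U\setminus C_U$ from outside $U$, because $U$ is a source set. By (1), no arc enters it from $C_U$. Hence $U\setminus C_U$ is a source set, and

$$b(C_U)=b(U)-b(U\setminus C_U)\le(\tau-1)-(\tau-1)=0.$$

Summing over all parts gives $b(W)\le0$. By hypothesis 1, $b(W)=|\delta^+(W)|-|\delta^-(W)|$. ∎

Call $S\subseteq V$ *balanced* if $|\delta^+(S)|=|\delta^-(S)|$. The function $|\delta^+(S)|-|\delta^-(S)|$ is additive. Consequently, if $S'\subseteq S$ are both balanced, then so is $S\setminus S'$.

In the next lemma and in Section 3, forests, components, paths, cycles and degrees refer to the underlying undirected multigraph.

**Lemma 4.** *There are disjoint sets $X,Y\subseteq A$ such that $X$ is source-removable, $Y$ is sink-removable, and $(V,X\cup Y)$ is a forest in which the vertex set of every component is balanced in $D$.*

**Proof.** Start with $X=Y=\emptyset$ and $W=V\setminus\{r\}$. While $W\ne\emptyset$, perform the following step.

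- **Grow.** If some $e\in\delta(W)$ can be added to $X$ keeping it source-removable, or to $Y$ keeping it sink-removable, make one such addition. Then delete from $W$ the end of $e$ that lies in $W$.
- **Restart.** If there is no such arc, delete an arbitrary vertex from $W$.

The process ends after $|V|-1$ steps. Between steps, $X$ is source-removable, $Y$ is sink-removable, and no arc of $X\cup Y$ has an end in $W$. In particular, no arc is chosen twice, so $X\cap Y=\emptyset$.

Consider the set $W$ just before a restart. Lemma 3, applied to $D$ and $X$, gives

$$|\delta^+(W)|\le|\delta^-(W)|.$$

Applied to the reverse of $D$ and to $Y$, it gives the opposite inequality. Thus $W$ is balanced.

Let $W_1\supset\dots\supset W_p$ be the sets $W$ just before the restarts, where possibly $p=0$. Put $W_0=V$ and $W_{p+1}=\emptyset$. All these sets are balanced. Hence the sets

$$K_i=W_i\setminus W_{i+1}\qquad(0\le i\le p)$$

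form a partition of $V$ into balanced sets. It remains to show that they are the components of a forest $(V,X\cup Y)$.

For $1\le i\le p$, no arc of $\delta(W_i)$ is ever chosen. Indeed, at the $i$th restart such an arc has not been chosen and cannot be added to either $X$ or $Y$. It cannot be added later, because $X$ and $Y$ only grow and removability passes to subsets. So every chosen arc has both ends in the same set $K_i$.

Order the vertices by putting $r$ first and the others in their order of deletion from $W$. Each vertex of $K_i$ other than its first is deleted in a growth step, whose arc joins it to an earlier vertex of $K_i$. These are all the chosen arcs in $K_i$, and they form a spanning tree of $K_i$. ∎

## 3. Proof of Theorem 2

Take $X$ and $Y$ from Lemma 4. Let $T$ be the set of vertices of odd degree in $D$. If $K$ is the vertex set of a component of $(V,X\cup Y)$, then

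$$|T\cap K|\equiv\sum_{v\in K}\deg_D(v)\equiv|\delta(K)|=2|\delta^+(K)|\equiv0\pmod2.$$

Pair up the vertices of $T$ within each component. Let $F\subseteq X\cup Y$ be the symmetric difference of the forest paths joining the pairs. The vertices of odd degree in $(V,F)$ are exactly those of $T$. Thus every vertex has even degree in $(V,A\setminus F)$.

Decompose $A\setminus F$ into undirected cycles, allowing cycles of length two, and choose a direction of traversal for each. Let $R_0$ consist of the arcs traversed forwards, and $B_0$ of those traversed backwards.

Let $U$ be a source set or a sink set. Each traversal leaves $U$ as often as it enters $U$, while all arcs of $\delta(U)$ point the same way. Therefore

$$|R_0\cap\delta(U)|=|B_0\cap\delta(U)|=\tfrac12|\delta(U)\setminus F|.\tag{2}$$

Define

$$R=R_0\cup(F\cap Y),\qquad B=B_0\cup(F\cap X).$$

These two sets partition $A$. For a source set $U$, equation (2) gives

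$$
\begin{aligned}
2|R\cap\delta(U)|
&=|\delta(U)\setminus F|+2|\delta(U)\cap F\cap Y|\\
&\ge|\delta(U)\setminus(F\cap X)|\\
&\ge|\delta(U)\setminus X|\\
&\ge\tau-1.
\end{aligned}
$$

By integrality,

$$|R\cap\delta(U)|\ge\left\lceil\frac{\tau-1}{2}\right\rceil=\left\lfloor\frac\tau2\right\rfloor.$$

Similarly, for a sink set $U$,

$$2|B\cap\delta(U)|=|\delta(U)\setminus F|+2|\delta(U)\cap F\cap X|\ge|\delta(U)\setminus Y|\ge\tau-1.$$

Hence $|B\cap\delta(U)|\ge\lfloor\tau/2\rfloor$. ∎

## 4. From the partition to disjoint dijoins

An *$r$-arborescence* is a spanning tree whose arcs are all directed away from $r$. We use the following classical result.

**Edmonds' theorem** ([4]; see also [8] and [11, Chapter 53]). *Let $H$ be a digraph with a vertex $r$. If at least $k$ arcs enter every nonempty set $U\subseteq V(H)\setminus\{r\}$, then $H$ has $k$ arc-disjoint $r$-arborescences. They can be found in polynomial time.*

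**Lemma 5.** *Suppose that $R\subseteq A$ satisfies $|R\cap\delta(U)|\ge k$ for every source set $U$. Then $R$ has pairwise disjoint subsets $R_1,\dots,R_k$, each of which meets $\delta(U)$ for every source set $U$.*

**Proof.** Form a digraph $H$ on $V$ by taking $k$ copies of every arc of $D$, together with one reversed arc $\bar e$ for each $e\in R$.

Let $\emptyset\ne U\subseteq V\setminus\{r\}$. If an arc of $D$ enters $U$, then its $k$ copies enter $U$ in $H$. Otherwise $U$ is a source set, and the reverses of the at least $k$ arcs in $R\cap\delta(U)$ enter $U$. By Edmonds' theorem, $H$ has arc-disjoint $r$-arborescences $Q_1,\dots,Q_k$.

Put $R_i=\{e\in R:\bar e\in Q_i\}$. These sets are pairwise disjoint. If $U$ is a source set, some arc of $Q_i$ enters $U$. This arc is not a copy of an arc of $D$, so it equals $\bar e$ for some $e\in R_i\cap\delta(U)$. ∎

**Proof of existence in Theorem 1.** Let $k=\lfloor\tau/2\rfloor$, and take $R,B$ from Theorem 2.

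Lemma 5 gives disjoint sets $R_1,\dots,R_k\subseteq R$, each meeting $\delta(U)$ for every source set $U$. Applied to the reverse of $D$, it gives disjoint sets $B_1,\dots,B_k\subseteq B$, each meeting $\delta(U)$ for every sink set $U$.

Every dicut is of one of these two kinds, so each $J_i=R_i\cup B_i$ is a dijoin. Since $R\cap B=\emptyset$, the dijoins $J_1,\dots,J_k$ are pairwise disjoint. ∎

## 5. The algorithm

If $D$ has no dicut, the empty set is a dijoin and there is nothing to compute. Otherwise $\tau\le|A|$.

We first implement the test in Lemma 4. Let $X$ be source-removable and let $e=uv\notin X$. The set $X\cup\{e\}$ fails to be source-removable exactly when some source set $U$ satisfies

$$u\in U,\qquad v\notin U,\qquad |\delta(U)\setminus X|\le\tau-1.\tag{3}$$

This is impossible if $u=r$, so assume $u\ne r$.

Build a network containing every arc of $D$ with capacity $\tau$, and the reverse of every arc of $A\setminus X$ with capacity $1$. Consider a nonempty set $U\subseteq V\setminus\{r\}$. If it is not a source set, its entering capacity is at least $\tau$. If it is a source set, its entering capacity is $|\delta(U)\setminus X|$. By the max-flow min-cut theorem, a source set satisfying (3) exists exactly when the maximum flow from $\{r,v\}$ to $u$ has value less than $\tau$.

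The test for sink-removability is the same in the reversed digraph. An arc that fails both tests never needs to be tested again, and an arc that passes a test is chosen. Thus the forest is found with at most $2|A|$ maximum-flow computations.

The set $F$ and the cycle decomposition in Section 3 are found by elementary graph searches. Finally, Section 4 applies the algorithm for Edmonds' theorem twice, to digraphs with at most $(\lfloor\tau/2\rfloor+1)|A|$ arcs. The whole construction takes polynomial time. This completes the proof of Theorem 1. ∎

## 6. Consequences and limits

A *feedback arc set* is a set of arcs meeting every directed cycle.

**Corollary 6.**

1. *If every arc of a digraph has a positive integer weight $w(e)$ and every dicut has weight at least $\tau$, then there are $\lfloor\tau/2\rfloor$ dijoins such that each arc $e$ lies in at most $w(e)$ of them.*
2. *If every directed cycle of a planar digraph has length at least $g$, then the digraph has $\lfloor g/2\rfloor$ pairwise disjoint feedback arc sets.*

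**Proof.** For part 1, replace each arc $e$ by $w(e)$ parallel arcs. Since all weights are positive, the same vertex sets define dicuts. Apply Theorem 1.

For part 2, treat the weak components separately and fix a plane embedding. Under planar duality, directed cycles correspond to the inclusion-wise minimal dicuts of the dual digraph. Thus every dicut of the dual has at least $g$ arcs, and dijoins of the dual correspond to feedback arc sets. Apply Theorem 1 to the dual. ∎

For comparison, the theorem of [3] together with the Four Colour Theorem gives $\lfloor g/4\rfloor$ in part 2.

**Proposition 7.** *For every $\tau\ge2$, the number $\lfloor\tau/2\rfloor$ in Theorem 2 cannot be replaced in both inequalities by a larger integer, even if the root may be chosen freely.*

**Proof.** Direct all edges of $K_{\tau,\tau}$ from one side to the other. The underlying graph is $\tau$-edge-connected, so every dicut has at least $\tau$ arcs.

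Suppose that for some root $r$, a partition $R,B$ satisfies both inequalities with an integer $k$ in place of $\lfloor\tau/2\rfloor$. Consider the sets $R\cap\delta(\{s\})$ for the sources $s\ne r$, and $B\cap\delta(\{t\})$ for the sinks $t\ne r$. These $2\tau-1$ sets are pairwise disjoint, and each has at least $k$ arcs. Hence

$$k\le\frac{\tau^2}{2\tau-1}<\frac{\tau+1}{2},$$

which gives $k\le\lfloor\tau/2\rfloor$. ∎

Theorem 1 is therefore the best general bound obtainable by covering the source sets and the sink sets of a fixed root with separate arcs. It does not settle Woodall's conjecture or Király's unrooted conjecture. The proof also does not cover arcs of weight zero, since the forest in Lemma 4 may need to use them.
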